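\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\cN{\mathcal N}
\newcommand\cH{\mathcal H}
\newcommand\cU{\mathcal U}
\newcommand\e{\epsilon}
\newcommand\bx{\mathbf x}
\newcommand\by{\mathbf y}
\newcommand\bz{\mathbf z}
\newcommand\norm[1]{\|#1\|}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gap}{gap}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Random walks on groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

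\begin{document}

\begin{abstract}
Let $G$ be a group of birational transformations of a projective variety of arbitrary dimension $d$. Call $G$ elementary if, on a subgroup of finite index, the dynamical degrees are given by $d$ real characters. We prove that degrees grow exponentially along almost every sample path of a random walk on a non-elementary group, with no moment condition. Under a first moment condition, the dynamical degrees satisfy the same law of large numbers as the degrees.

It follows that every non-elementary $G$ contains a free group of rank two whose non-trivial elements all have dynamical degree greater than one. We also prove that a finitely generated group with no such element has polynomial degree growth. In particular, no birational transformation has intermediate degree growth.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible projective variety of dimension $d\ge2$ over an algebraically closed field of any characteristic. Fix an ample real class $L$ with $(L^d)=1$. The \emph{degrees} and \emph{dynamical degrees} of a birational transformation $g\in\Bir(X)$ are
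\[ \deg_k(g):=\big((g^*L)^k\cdot L^{d-k}\big),\qquad \lambda_k(g):=\lim_{n\to\infty}\deg_k(g^n)^{1/n}, \]
for $0\le k\le d$, where intersections are computed on a model on which $g$ is a morphism. If $X=\mathbf P^d$, then $\deg_1(g)$ is the degree of the polynomials defining $g$. We call $g$ \emph{loxodromic} if $\lambda_1(g)>1$.

We call a subgroup $G$ of $\Bir(X)$ \emph{elementary} if it has a finite index subgroup $G_0$ with homomorphisms $\chi_1,\dots,\chi_d\colon G_0\to\R$ such that
\begin{equation}\label{eq:elementary}
\log\lambda_k(g)=\max_{|I|=k}\ \sum_{i\in I}\chi_i(g)\qquad\text{for all $g\in G_0$ and all $k$.}
\end{equation}
The non-loxodromic elements of $G_0$ then form a normal subgroup, and the quotient embeds in $\R^{d-1}$. There is a simple test: it will turn out that $G$ is non-elementary exactly when some commutator $[f^{d!},g^{d!}]$ with $f,g\in G$ is loxodromic.

A probability measure $\mu$ on a countable group $G$ is \emph{admissible} if every element of $G$ is a product of elements of its support. We write $w_n=g_1\cdots g_n$ for the product of $n$ independent elements with law $\mu$.

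When $d=2$, the group $\Bir(X)$ acts on an infinite-dimensional hyperbolic space, and the work of Maher and Tiozzo \cite{MT} on non-proper hyperbolic spaces describes the growth of $\deg_1(w_n)$ and $\lambda_1(w_n)$. When $d\ge3$ no hyperbolic space can play this role. Indeed $\Bir(\mathbf P^d)$ contains $SL_d(\Z)$, all of whose actions on hyperbolic spaces are elementary \cite{Haettel}. Our aim is a theory which allows for higher rank and for the failure of local compactness at the same time.

\subsection{Results}

We begin with positive drift.

\begin{theorem}\label{thm:drift}
Let $G$ be a countable non-elementary subgroup of $\Bir(X)$, and let $\mu$ be an admissible probability measure on $G$. Then there is $c>0$ such that almost surely
\[ \liminf_{n\to\infty}\frac1n\log\deg_1(w_n)\ge c. \]
\end{theorem}

Say that $\mu$ has \emph{finite first moment} if $\sum\mu(g)\log\deg_1(g)<\infty$. In that case Kingman's theorem gives constants $\ell_k$ with $\frac1n\log\deg_k(w_n)\to\ell_k$ almost surely.

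\begin{theorem}\label{thm:lln}
Let $\mu$ be a probability measure with finite first moment on a countable subgroup of $\Bir(X)$.
\begin{enumerate}
\item For every $k$, we have $\frac1n\log\lambda_k(w_n)\to\ell_k$ in probability.
\item Suppose $2\ell_k>\ell_{k-1}+\ell_{k+1}$. Then almost surely the ratio
\[ \big(w_n^*A_1\cdots w_n^*A_k\cdot L^{d-k}\big)/\deg_k(w_n) \]
converges for all nef classes $A_1,\dots,A_k$ on birational models of $X$.
\item Suppose $\mu$ is symmetric and $\ell_1>0$. Then with probability tending to one, $w_n$ and an independent copy $w_n'$ freely generate a free group whose non-trivial elements are all loxodromic.
\end{enumerate}
\end{theorem}

Random walks do not appear in the next two statements, but they are the means of proof. The first is an alternative of Tits type in every dimension.

\begin{theorem}\label{thm:tits}
Every subgroup $G$ of $\Bir(X)$ satisfies exactly one of the following.
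\begin{enumerate}
\item $G$ contains a free group of rank two whose non-trivial elements are all loxodromic.
\item $G$ is elementary, and \eqref{eq:elementary} holds on a normal subgroup of index at most $d!$.
\end{enumerate}
\end{theorem}

The second describes the groups without loxodromic elements. We write $|g|$ for word length.

\begin{theorem}\label{thm:poly}
There is a constant $a$, depending only on $d$, with the following property. If $G$ is a finitely generated subgroup of $\Bir(X)$ with no loxodromic element, then there is $C$ such that
\[ \deg_1(g)\le C(1+|g|)^{a}\qquad\text{for all } g\in G. \]
\end{theorem}

Thus the maximal degree on the ball of radius $n$ in a finitely generated group either grows exponentially or is bounded by a polynomial in $n$. For cyclic groups this reads as follows.

\begin{corollary}\label{cor:poly}
If $g\in\Bir(X)$ and $\lambda_1(g)=1$, then $\deg_1(g^n)\le C_g\,n^a$ for all $n\ge1$.
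\end{corollary}

\subsection{Examples and discussion}

\qquad\newline
\emph{Surfaces.} For $d=2$ there are more precise results. Degree growth was classified by Diller and Favre \cite{DF}, and Cantat \cite{Cantat} used the Picard--Manin space to prove a Tits alternative. Random walks are treated in \cite{MT,MT2}, and random pullbacks of curves by Nerri\`ere \cite{Nerriere}.

\emph{Monomial maps.} A matrix in $GL_d(\Z)$ defines a birational transformation of $\mathbf P^d$, for which $\lambda_k$ is the product of the $k$ largest moduli of eigenvalues \cite{FW}. Here Theorem \ref{thm:drift} is a form of Furstenberg's theorem on positivity of the Lyapunov exponent \cite{Furstenberg}. Part (1) of Theorem \ref{thm:lln} is the law of large numbers for the spectral radius, see Aoun and Sert \cite{AS}.

\emph{Automorphisms.} A group of regular automorphisms acts linearly on a finite-dimensional space of classes. In this setting, results like Theorem \ref{thm:tits} are due to Dinh and Sibony \cite{DS04} for abelian groups and to Zhang \cite{Zhang} in general. Birational maps do not act on any such space.

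\emph{Birational maps in higher dimension.} The limits $\lambda_k$ exist by work of Dinh and Sibony \cite{DS05}, Truong \cite{Truong} and Dang \cite{Dang}. Hindes \cite{Hindes} applied Kingman's theorem to degrees of random compositions. Dang \cite{DangTame} obtained positive drift for tame automorphisms of an affine quadric threefold, using a hyperbolic complex particular to that group. Dang and Favre \cite{DangFavre} studied the action of a single map on spaces of classes on all models.

The closest earlier work is that of Xie \cite{Xie}, who bounds the dynamical degrees of a single map from below using finitely many mixed degrees, and proves that they are lower semicontinuous in families. Our Corollary \ref{cor:avalanche} is a bound of this kind for arbitrary products, and Lemma \ref{lem:semicont} is an abstract version of a special case of his semicontinuity theorem. For the question of which degree sequences occur, including that of intermediate growth, see Urech \cite{Urech} and Cantat and Xie \cite{CX}. To our knowledge, Theorems \ref{thm:drift}--\ref{thm:poly} are new for $d\ge3$.

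\emph{What is not proved.} Theorem \ref{thm:tits} is not the full Tits alternative for $\Bir(X)$. A group without loxodromic elements may contain free subgroups, and we do not show that it is otherwise virtually solvable. The exponent $a$ comes from a compactness argument and is not explicit. In contrast with \cite{MT}, our estimate for $\lambda_1(w_n)$ needs a first moment.

\subsection{Outline of the argument}

The only fact from algebraic geometry that we use is the Khovanskii--Teissier inequality. We therefore work with an arbitrary cone carrying a $d$-linear form which satisfies it, and call this a \emph{Lorentzian cone}, after the Lorentzian polynomials of Br\"and\'en and Huh \cite{BH}. The four theorems are proved for all groups preserving such a structure. The following example is a useful guide.

\begin{example}[Matrices]\label{ex:matrices}
Positive semidefinite $d\times d$ matrices, with the mixed discriminant, form a Lorentzian cone on which $SL_d(\R)$ acts. Its faces correspond to the linear subspaces of $\R^d$.
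\end{example}

For matrices, one proves positivity of the exponent by passing to strongly irreducible subquotients and then using compactness of projective space. In our setting there is no vector space $\R^d$, and there is no compactness.

\begin{example}[Pencils of lines]
For $p\in\mathbf P^2$, let $\theta_p$ be the class of the pencil of lines through $p$. Then $(\theta_p\cdot L)=1$ and $(\theta_p^2)=0$, while $(\theta_p\cdot\theta_q)=1$ for $p\ne q$. So the $\theta_p$ form an infinite, bounded and uniformly separated family.
\end{example}

\emph{Flats.} We enlarge the cone by taking an ultrapower, so that each bounded sequence of classes defines a class. Every class generates a face, which we call a \emph{flat}, with a rank between $0$ and $d$. A flat of rank $r$ gives two new Lorentzian cones, of degrees $r$ and $d-r$, which behave like a subspace and a quotient. So we can argue by induction on $d$, even though flats need not come from fibrations of $X$.

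\emph{Positive functionals.} If no proper flat has a finite orbit, we take a stationary measure on the compact space of positive functionals on the cone. This space plays the part of the horofunction compactification in \cite{MT}. We show that a typical functional computes the degree along the whole sample path up to a bounded factor. This forces either positive drift or boundedness of the group.

\emph{From local to global.} To pass from degrees to dynamical degrees we prove a version for Lorentzian cones of the avalanche principle of Goldstein and Schlag \cite{GS}, see also \cite{DK}. It yields the free subgroups. It also makes subexponential growth of degrees uniform over all cones, and we then obtain polynomial growth by changing the base class at each dyadic scale.

\emph{Plan of the paper.} Section \ref{sec:background} sets up Lorentzian cones and their basic inequalities, and Section \ref{sec:flats} studies flats. Theorem \ref{thm:drift} is proved in Section \ref{sec:drift}, Theorems \ref{thm:lln} and \ref{thm:tits} in Section \ref{sec:applications}, and Theorem \ref{thm:poly} in Section \ref{sec:poly}. The appendix contains the estimate behind the avalanche principle.

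\section{Background on Lorentzian cones}\label{sec:background}

\subsection{Notation}

We write a symmetric multilinear form as a product $(x_1\cdots x_d)$, and use bold letters for lists of factors. Throughout, $K:=4^{d^2}$.

\begin{definition}
A \emph{Lorentzian cone} of degree $d\ge1$ is a convex cone $\cN$ in a real vector space, with a symmetric $d$-linear form on its span, such that:
\begin{enumerate}
\item the form is non-negative on $\cN^d$, and $(A^d)>0$ for some $A\in\cN$;
\item if $d\ge2$, then for all $x,y\in\cN$ and $\bz\in\cN^{d-2}$,
\begin{equation}\label{eq:KT}
(xy\bz)^2\ge(x^2\bz)(y^2\bz).
\end{equation}
\end{enumerate}
\end{definition}

Elements of $\cN$ are called \emph{classes}, and a class $A$ is \emph{big} if $(A^d)>0$. We write $x\preceq y$ if $(x\bz)\le(y\bz)$ for all $\bz\in\cN^{d-1}$. Products of classes are monotone in each factor for this relation. Fixing $j<d$ of the factors gives a Lorentzian cone of degree $d-j$, provided that some class remains big.

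\begin{example}[Nef classes]\label{ex:nef}
Let $\cN(X)$ be the direct limit, under pullback, of the nef cones of the normal projective birational models of $X$. Any finite set of classes is defined on a common model, and their intersection numbers do not depend on the model. Inequality \eqref{eq:KT} is the Khovanskii--Teissier inequality, which holds in any characteristic \cite[\S1.6]{Laz}. The group $\Bir(X)$ acts on $\cN(X)$ by $gx:=(g^{-1})^*x$, preserving the form.
\end{example}

\subsection{Two inequalities}

The first is a form of Ptolemy's inequality.

\begin{lemma}\label{lem:ptolemy}
Fix $\bz\in\cN^{d-2}$ and $x_1,\dots,x_4\in\cN$, and put $b_{ij}=(x_ix_j\bz)$. Then each of the numbers
\[ p=\sqrt{b_{12}b_{34}},\qquad q=\sqrt{b_{13}b_{24}},\qquad r=\sqrt{b_{14}b_{23}} \]
is at most the sum of the other two.
\end{lemma}

\begin{proof}
After adding a small multiple of a big class to every class, we may assume that all $b_{ij}>0$. Let $x=\sum x_i$, and let $y$ be a real combination of the $x_i$ with $(xy\bz)=0$. For small $\e$ we have $x+\e y\in\cN$, and \eqref{eq:KT} for $x$ and $x+\e y$ gives $(y^2\bz)\le0$. So the matrix $(b_{ij})$ has at most one positive eigenvalue. This remains true when its diagonal is replaced by zero. The new matrix is non-zero and traceless, so it has exactly one positive eigenvalue, and its determinant is at most $0$. This determinant equals
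\[ -(p+q+r)(q+r-p)(p+r-q)(p+q-r), \]
which would be positive if one of the three inequalities failed.
\end{proof}

The second is known as the reverse Khovanskii--Teissier inequality. That it is a formal consequence of \eqref{eq:KT} was shown by Hu and Xiao \cite{HX}. We include the short proof.

\begin{lemma}
For $A\in\cN$, $\bx\in\cN^k$ and $\by\in\cN^{d-k}$,
\begin{equation}\label{eq:rKT}
(A^d)(\bx\by)\le K(\bx A^{d-k})(A^k\by).
\end{equation}
\end{lemma}

\begin{proof}
As before we may assume that all products are positive. Put $p(i,j)=(x_1\cdots x_i\,y_1\cdots y_j\,A^{d-i-j})$. Lemma \ref{lem:ptolemy} for the classes $A,A,x_{i+1},y_{j+1}$ gives
\[ p(i,j)\,p(i+1,j+1)\le4\,p(i+1,j)\,p(i,j+1). \]
The product of these inequalities over $0\le i<k$ and $0\le j<d-k$ telescopes to \eqref{eq:rKT}.
\end{proof}

The case $k=1$ is a numerical form of Siu's inequality: if $A$ is big, then
\begin{equation}\label{eq:siu}
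x\preceq K\,\frac{(xA^{d-1})}{(A^d)}\,A\qquad\text{for all }x\in\cN.
\end{equation}
In particular any two big classes dominate positive multiples of each other, and a product of big classes is positive.

\subsection{Degrees}

A \emph{similitude} is a linear automorphism $g$ of the span of $\cN$ which satisfies $g\cN=\cN$ and multiplies the form by a constant $\det g>0$. It preserves $\preceq$. It is an \emph{isometry} if $\det g=1$. Replacing $g$ by $(\det g)^{-1/d}g$ turns an action by similitudes into an action by isometries, which we call its \emph{normalization}. Actions need not be faithful. For a big class $A$, put
\[ N_k(g;A):=\big((gA)^kA^{d-k}\big)/(A^d). \]
By \eqref{eq:KT} this is log-concave in $k$, with $N_0=1$ and $N_d=\det g$. By \eqref{eq:siu}, a change of $A$ changes $N_k$ by a factor bounded independently of $g$. Applying \eqref{eq:rKT} with $gA$ in place of $A$ gives
\begin{equation}\label{eq:submult}
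N_k(gh;A)\le K\,N_k(g;A)\,N_k(h;A).
\end{equation}
Hence $\Lambda_k(g):=\lim N_k(g^n;A)^{1/n}$ exists, is independent of $A$, is log-concave in $k$, and satisfies
\begin{equation}\label{eq:upper}
(\det g)^{k/d}\le\Lambda_k(g)\le K\,N_k(g;A)\qquad\text{for every big }A.
\end{equation}
The \emph{spectrum} of $g$ is the multiset of the $d$ numbers $\log(\Lambda_k/\Lambda_{k-1})$. Thus $\log\Lambda_k$ is the sum of its $k$ largest entries. An isometry is \emph{loxodromic} if its spectrum is not identically zero. An action is \emph{elementary} if there are homomorphisms $\chi_1,\dots,\chi_d$ from a finite index subgroup to $\R$ whose values list the spectrum of each element of that subgroup. Normalization does not affect this property.

We fix a big class $L$ with $(L^d)=1$, and write $N_k(g)=N_k(g;L)$ and $\norm x=(xL^{d-1})$. For an isometry $g$ we put $\norm g=\norm{gL}=N_1(g)$. Then
\begin{equation}\label{eq:norms}
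x\preceq K\norm xL,\qquad \norm g\ge1,\qquad \norm{g^{-1}}=N_{d-1}(g)\le\norm g^{d-1}.
\end{equation}
A set of isometries is \emph{bounded} if $\norm g$ is bounded on it.

In Example \ref{ex:nef} we have $\deg_k=N_{d-k}$ and $\lambda_k=\Lambda_{d-k}$. So the words loxodromic and elementary have the same meaning as in the introduction, the characters differing by a sign. By \eqref{eq:norms}, each of $\log\deg_1(g)$ and $\log\norm g$ is at most $d-1$ times the other. It therefore suffices to prove our theorems for $\norm g$, $N_k$ and $\Lambda_k$.

\subsection{Ultraproducts}

Fix a non-principal ultrafilter $\cU$ on the positive integers. Let $\cN_n$ be Lorentzian cones of degree $d$, with base classes $L_n$ satisfying $(L_n^d)=1$. Their \emph{ultraproduct} is the cone of sequences $x_n\in\cN_n$ with $\sup\norm{x_n}<\infty$, and its form is the $\cU$-limit of the forms. This limit is finite by \eqref{eq:norms}. The result is a Lorentzian cone with base class $(L_n)$, on which any sequence of isometries with $\sup\norm{g_n}<\infty$ acts as an isometry.

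If all the cones and base classes are the same, we obtain the \emph{ultrapower} $\cN^*$. It contains $\cN$ as the constant sequences, and each isometry of $\cN$ acts on $\cN^*$ with unchanged degrees.

\section{Flats}\label{sec:flats}

\subsection{Rank}

The \emph{rank} $\rk\theta$ of a class is the largest $r$ with $(\theta^rL^{d-r})>0$. It is independent of $L$, and any product containing more than $r$ factors $\theta$ vanishes. The \emph{flat} of $\theta$ is
\[ F(\theta):=\{x\in\cN:\ x\preceq C\theta\text{ for some }C>0\}, \]
and its rank is by definition $\rk\theta$. A flat is \emph{proper} if its rank is neither $0$ nor $d$. In Example \ref{ex:matrices}, $F(\theta)$ consists of the matrices whose image lies in that of $\theta$.

\begin{lemma}\label{lem:rank}
If $\rk(x+\theta)=\rk\theta$, then $x\in F(\theta)$. Consequently, if $\theta$ and $\theta'$ have rank $r$ and different flats, then $\rk(\theta+\theta')>r$.
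\end{lemma}

\begin{proof}
Let $r=\rk\theta$ and $A=\theta+\e L$, where $0<\e<1$. Then $(A^d)\ge\e^{d-r}(\theta^rL^{d-r})$. By hypothesis $(x\theta^jL^{d-1-j})=0$ for $j\ge r$, so $(xA^{d-1})$ is at most a constant times $\e^{d-r}$. By \eqref{eq:siu}, $x\preceq C(\theta+\e L)$ with $C$ independent of $\e$. Now let $\e\to0$.
\end{proof}

\subsection{Restriction and quotient}

Let $F=F(\theta)$ be a proper flat of rank $r$.

\begin{lemma}\label{lem:factor}
For $\bx,\bx'\in F^r$ and $\by,\by'\in\cN^{d-r}$, we have $(\bx\by)(\bx'\by')=(\bx\by')(\bx'\by)$.
\end{lemma}

\begin{proof}
Suppose first that $\bx,\bx'$ differ only in one entry, equal to $x,x'$ respectively, and that $\by,\by'$ differ only in one entry, equal to $y,y'$. Let $\bz$ be the list of the $d-2$ common entries. The product $(xx'\bz)$ has $r+1$ factors in $F$, so it vanishes. Lemma \ref{lem:ptolemy} then gives $(xy\bz)(x'y'\bz)=(xy'\bz)(x'y\bz)$.

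In general, add $\e\theta$ to the entries of $\bx,\bx'$ and $\e L$ to those of $\by,\by'$, so that the relevant products are positive. Change the entries one at a time, multiply the resulting identities, and let $\e\to0$.
\end{proof}

The \emph{restriction} to $F$ is the cone $F$ with the form $\bx\mapsto(\bx L^{d-r})$. It is Lorentzian of degree $r$, and $\theta$ is big in it. The \emph{quotient} $Q$ is the cone $\cN$ with the form $\by\mapsto(\theta^r\by)$. It is Lorentzian of degree $d-r$, and $L$ is big in it. By Lemma \ref{lem:factor}, other choices of $\theta$ and $L$ only multiply these forms by positive constants. So an isometry $g$ with $gF=F$ acts on both cones by similitudes. Write $N_i^F(g)$ and $N_j^Q(g)$ for its degrees on them, with base classes $\theta$ and $L$. Lemma \ref{lem:factor} gives
\begin{equation}\label{eq:product}
N_i^F(g)\,N_j^Q(g)=\frac{\big((g\theta)^i\,\theta^{r-i}\,(gL)^j\,L^{d-r-j}\big)}{(\theta^rL^{d-r})}.
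\end{equation}

The next statement is an analogue of the product formula of Dinh and Nguy\^en \cite{DN} for maps which preserve a fibration.

\begin{proposition}\label{prop:split}
The following hold for isometries $g$ with $gF=F$.
\begin{enumerate}
\item $N_i^F(g)N_j^Q(g)\le C\,N_{i+j}(g)$, with $C$ independent of $g$.
\item As $t\to\infty$, the number $N_k(g;L+t\theta)$ converges to a convex combination of the products $N_i^F(g)N_j^Q(g)$ with $i+j=k$. The convergence is uniform for $g$ in bounded sets.
\item The spectrum of $g$ is the union of its spectra on $F$ and on $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\theta\preceq K\norm\theta L$ and $g\theta\preceq K\norm\theta\,gL$, part (1) follows from \eqref{eq:product}.

The numerator and denominator of $N_k(g;L+t\theta)$ are polynomials in $t$ of degree at most $r$, whose coefficients are bounded for $g$ in a bounded set. By \eqref{eq:product}, the ratio of the coefficients of $t^r$ is
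\[ \binom dr^{-1}\sum_{i+j=k}\binom ki\binom{d-k}{r-i}N_i^F(g)\,N_j^Q(g). \]
This proves (2).

Apply (1) and (2) to $g^n$, and use \eqref{eq:upper} with $A=L+t\theta$. We obtain
\[ K^{-1}\Lambda_k(g)^n\le\max_{i+j=k}N_i^F(g^n)\,N_j^Q(g^n)\le C\,N_k(g^n). \]
Taking $n$-th roots gives $\Lambda_k=\max_{i+j=k}\Lambda_i^F\Lambda_j^Q$, which is (3).
\end{proof}

\subsection{Elementary actions}

\begin{lemma}\label{lem:elementary}
If an action of $G$ is elementary, then the characters $\chi_i$ can be defined on the kernel of a homomorphism from $G$ to the symmetric group $S_d$. If the action of each finitely generated subgroup of $G$ is elementary, then so is the action of $G$.
\end{lemma}

\begin{proof}
We may assume that the $\chi_i$ are defined on a normal subgroup $G_0$ of finite index. The spectrum is invariant under conjugation. So for each $f\in G$, the group $G_0$ is the union, over $\sigma\in S_d$, of the subgroups
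\[ \{g\in G_0:\ \chi_i(fgf^{-1})=\chi_{\sigma(i)}(g)\text{ for all }i\}. \]
By B.~H.~Neumann's lemma one of them has finite index, and it equals $G_0$ because $\R$ is torsion-free. Hence $G$ permutes the set of distinct characters among the $\chi_i$. Let $G_1\supseteq G_0$ be the kernel of this action. Each $\chi_i$ is $G_1$-invariant, so its transfer to $G_1$, divided by $[G_1:G_0]$, is a homomorphism extending it. The spectrum of $g^n$ is $n$ times that of $g$ for $n\ge1$, so the extensions list the spectra of all elements of $G_1$.

For the second claim, choose such a homomorphism to $S_d$ and such characters for each finitely generated subgroup $H$. Take an ultrafilter on the set of these subgroups which contains $\{H:g\in H\}$ for each $g\in G$. At a given $g$ the chosen maps take only finitely many values, and their limits along the ultrafilter are the required homomorphisms for $G$.
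\end{proof}

\section{Positive drift}\label{sec:drift}

The following result contains Theorem \ref{thm:drift}.

\begin{theorem}\label{thm:drift2}
Let a countable group $G$ have a non-elementary action by isometries on a Lorentzian cone, and let $\mu$ be admissible. Then the random walk has positive drift, meaning that $\liminf\frac1n\log\norm{w_n}$ is almost surely equal to a constant in $(0,\infty]$.
\end{theorem}

By \eqref{eq:submult} this lower limit is unchanged when the first step is deleted. So it is almost surely constant, and only its positivity is in question.

Replacing $\cN$ by the cone generated by the orbit $GL$ does not change any degree, and we do so from now on. We then call the action \emph{irreducible} if no proper flat of $\cN^*$ has a finite $G$-orbit. The main case is the following.

\begin{proposition}\label{prop:irreducible}
Let a countable group $G$ act irreducibly by isometries, and let $\mu$ be admissible. Then either $G$ is bounded, or the random walk has positive drift.
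\end{proposition}

Its proof occupies the next three subsections, and has three steps.
\begin{enumerate}
\item A random positive functional $\xi$ is unlikely to be small on any given class (Lemma \ref{lem:nonconc}).
\item Almost surely $\xi(w_nL)$ is comparable to $\norm{w_n}$ for all $n$ at once (Lemma \ref{lem:hitting}).
\item The cocycle $\log\xi(w_nL)$ is therefore bounded below, so it grows linearly unless it is a coboundary.
\end{enumerate}

\subsection{Stationary measures}

Let $\cH$ be the set of linear functionals $\xi$ on the span of $\cN$ such that $\xi(L)=1$, and $\xi(x)\le\xi(y)$ for all classes $x\preceq y$. It contains the functional $x\mapsto(xL^{d-1})$. By \eqref{eq:norms} we have $0\le\xi(x)\le K\norm x$ on $\cN$. As $\cN$ is countably generated, $\cH$ is compact and metrizable in the topology of pointwise convergence. Since $gL$ is big, there is $C_g$ with $C_g^{-1}\le\xi(gL)\le C_g$ for all $\xi\in\cH$. Hence
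\[ (\xi\cdot g)(x):=\xi(gx)/\xi(gL) \]
defines a continuous right action of $G$ on $\cH$. By compactness there is a probability measure $\nu$ on $\cH$ with $\nu=\sum\mu(g)\,\nu\cdot g$. Put
\[ f(\e):=\sup\big\{\nu\{\xi:\xi(x)\le\e\}\ :\ x\in\cN,\ \norm x=1\big\}. \]
The next proof is Furstenberg's maximal mass argument \cite{Furstenberg}, carried out on flats of the ultrapower.

\begin{lemma}\label{lem:nonconc}
We have $f(\e)\to0$ as $\e\to0$.
\end{lemma}

\begin{proof}
For $\theta=(\theta_n)\in\cN^*$ define
\[ m(\theta):=\lim_{\e\to0}\ \lim_{\cU}\ \nu\{\xi:\xi(\theta_n)\le\e\}. \]
We need three properties of $m$.

First, $m(\theta)$ depends only on the flat of $\theta$. Indeed, suppose $\theta'\preceq C\theta$ in $\cN^*$, and fix $\e>0$. With $A_n=\theta_n+\e L$, the ratio $(\theta_n'A_n^{d-1})/(A_n^d)$ has $\cU$-limit at most $C$. So \eqref{eq:siu} gives $\theta_n'\preceq K(C+1)A_n$ for $\cU$-almost every $n$. For such $n$, the inequality $\xi(\theta_n)\le\e$ implies $\xi(\theta_n')\le2K(C+1)\e$. Hence $m(\theta')\ge m(\theta)$. In particular $m(\theta)=m(L)=0$ if $\theta$ is big.

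Second, stationarity gives
\[ \nu\{\xi(\theta_n)\le\e\}=\sum_g\mu(g)\,\nu\{\xi(g\theta_n)\le\e\,\xi(gL)\}. \]
The series converges uniformly, and $C_g^{-1}\le\xi(gL)\le C_g$. Passing to the limit,
\begin{equation}\label{eq:harmonic}
m(\theta)=\sum_g\mu(g)\,m(g\theta).
\end{equation}

Third, if $\xi$ is at most $\e$ on two classes, then it is at most $2\e$ on their sum. So by inclusion and exclusion, any finite family $\theta^1,\dots,\theta^q$ in $\cN^*$ satisfies
\begin{equation}\label{eq:inclusion}
\sum_im(\theta^i)-\sum_{i<j}m(\theta^i+\theta^j)\le1.
\end{equation}

Suppose the lemma fails. Then there are classes $\theta_n$ with $\norm{\theta_n}=1$ for which $\nu\{\xi(\theta_n)\le1/n\}$ is bounded away from zero. They define a class of positive rank on which $m>0$. Let $r$ be the largest rank of a class on which $m>0$, so that $0<r<d$. By Lemma \ref{lem:rank} and \eqref{eq:inclusion}, the sum of $m$ over all flats of rank $r$ is at most $1$. Hence $m$ attains its maximum over these flats on a finite non-empty set. By \eqref{eq:harmonic} this set is preserved by the support of $\mu$, and so by $G$. This contradicts irreducibility.
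\end{proof}

\subsection{Functionals along the sample path}

\begin{lemma}\label{lem:span}
There are a finite set $H\subset G$ and $c>0$ such that for all $u,v\in G$, some $h\in H$ satisfies $\norm{uhv}\ge c\norm u\norm v$.
\end{lemma}

\begin{proof}
For a finite set $H$ and a class $x$, write $x_H=\sum_{h\in H}hx$. We claim that there are $H$ and $c'>0$ with
\begin{equation}\label{eq:span}
c'\norm xL\preceq x_H\qquad\text{for all }x\in\cN.
\end{equation}
If not, exhaust $G$ by increasing finite sets $H_n$, and choose $\theta_n$ with $\norm{\theta_n}=1$ such that $L/n\not\preceq(\theta_n)_{H_n}$. Let $\theta=(\theta_n)\in\cN^*$, and choose $H$ to maximize the rank of $\theta_H$. This rank is positive. For $g\in G$, the classes $\theta_H$, $\theta_{gH}$ and $\theta_{H\cup gH}$ have the same rank, so they have the same flat by Lemma \ref{lem:rank}. Thus the flat of $\theta_H$ is $G$-invariant, and $\theta_H$ is big by irreducibility. Now \eqref{eq:siu} shows that $(\theta_n)_H$ dominates a fixed positive multiple of $L$ for $\cU$-almost every $n$. This contradicts the choice of $\theta_n$, and proves the claim.

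Take $x=vL$ in \eqref{eq:span}, apply $u$, and multiply by $L^{d-1}$. This gives $c'\norm u\norm v\le\sum_{h\in H}\norm{uhv}$.
\end{proof}

Let $\xi$ have law $\nu$ and be independent of the walk, and put $\rho(g)=\xi(gL)/\norm g$. The following stopping time argument is adapted from the estimate for the probability of hitting a shadow in \cite[Section 5]{MT}.

\begin{lemma}\label{lem:hitting}
Almost surely, $\inf_n\rho(w_n)>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:submult} and \eqref{eq:norms}, $\xi(uhvL)\le K^2\norm h\norm v\,\xi(uL)$. So Lemma \ref{lem:span} gives a constant $C$ such that
\begin{equation}\label{eq:persist}
\min_{h\in H}\rho(uhv)\le C\rho(u)\qquad\text{for all }u,v\in G\text{ and }\xi\in\cH.
\end{equation}
Choose $p>0$ and integers $k(h)$ with $\mu^{*k(h)}(h)\ge p$ for $h\in H$.

Let $\tau$ be the first time $j$ with $\rho(w_j)\le\e$, and fix $n$. Condition on $\xi$ and $g_1,\dots,g_j$, on the event $\tau=j\le n$. Let $v$ be an independent element with law $\mu^{*(n-j)}$. By \eqref{eq:persist}, the probabilities of the events $\rho(w_jhv)\le C\e$, for $h\in H$, have sum at least $1$. The next $k(h)$ steps of the walk have product $h$ with probability at least $p$. Hence the conditional probabilities of the events $\rho(w_{n+k(h)})\le C\e$ have sum at least $p$. Integrating, and using the independence of $\xi$ and the walk, we get
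\[ p\,\P(\tau\le n)\le\sum_{h\in H}\P\big(\rho(w_{n+k(h)})\le C\e\big)\le|H|\,f(C\e). \]
Let $n\to\infty$ and then $\e\to0$, and apply Lemma \ref{lem:nonconc}.
\end{proof}

\subsection{The irreducible case}

We use an argument for stationary sums in the style of Kesten \cite{Kesten} and Guivarc'h and Raugi \cite{GR}. It needs no integrability.

\begin{proof}[Proof of Proposition \ref{prop:irreducible}]
The map
\[ T(\xi,g_1,g_2,\dots)=(\xi\cdot g_1,g_2,\dots) \]
preserves the joint law of $\xi$ and the steps. The functions $S_n=\log\xi(w_nL)$ satisfy $S_n=\sum_{i<n}S_1\circ T^i$. By Lemma \ref{lem:hitting}, and since $\norm{w_n}\ge1$, the function $\psi=\inf_{n\ge0}S_n$ almost surely lies in $(-\infty,0]$. Put
\[ \varphi:=S_1+\psi\circ T-\psi=\inf_{n\ge1}S_n-\psi\ge0. \]
Then
\begin{equation}\label{eq:cocycle}
S_n=\sum_{i<n}\varphi\circ T^i+\psi-\psi\circ T^n\ \ge\ \sum_{i<n}\varphi\circ T^i+\psi.
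\end{equation}
Suppose $\varphi$ is not almost surely zero. Birkhoff's theorem for $\min\{\varphi,1\}$ shows that $\liminf S_n/n>0$ with positive probability. Since $S_n\le\log(K\norm{w_n})$, the drift is positive.

Now suppose $\varphi=0$ almost surely. By \eqref{eq:cocycle} the laws of the $S_n$ are tight, and by Lemma \ref{lem:hitting} so are those of the $\norm{w_n}$. Choose a bounded set $B\subset G$ with $\P(w_n\in B)\ge9/10$ for all $n\ge0$. We show that $G=B^{-1}BB^{-1}$, which is bounded.

Given $g\in G$, choose $k$ with $q=\mu^{*k}(g)>0$. Let $u_1,\dots,u_n$ be independent with law $\mu^{*k}$, let $I$ be an independent uniform index, and replace $u_I$ by $g$. The law of the modified sequence has density $\#\{i:u_i=g\}/(nq)$ with respect to the original law, and this density tends to $1$ in $L^1$. So for large $n$ the product
\[ (u_1\cdots u_{I-1})\,g\,(u_{I+1}\cdots u_n) \]
lies in $B$ with probability at least $8/10$. Each of the two bracketed factors lies in $B$ with probability at least $9/10$. The three events therefore intersect, and $g\in B^{-1}BB^{-1}$.
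\end{proof}

\subsection{Positive drift: end of proof}

\begin{proof}[Proof of Theorem \ref{thm:drift2}]
We use induction on $d$. A bounded action is elementary, so the irreducible case, which includes $d=1$, follows from Proposition \ref{prop:irreducible}.

Otherwise a normal subgroup $G_0$ of finite index preserves a proper flat $F$ of $\cN^*$, of rank $r$ say. By Proposition \ref{prop:split}(3), at least one of its actions on $F$ and on $Q$ is non-elementary. Let $\norm g_F$ and $\norm g_Q$ be the norms for the normalizations of these two actions. Both are at least $1$. The determinants of $g$ on $F$ and on $Q$ have product $1$, by \eqref{eq:product}. So Proposition \ref{prop:split}(1) gives
\[ \norm g_F^{\,r}\,\norm g_Q^{\,d-r}=N_1^F(g)^r\,N_1^Q(g)^{d-r}\le C^d\norm g^d. \]
By induction, every admissible random walk on $G_0$ has positive drift in $\cN$.

Let $\tau_0<\tau_1<\cdots$ be the times at which $w_n$ lies in a given coset of $G_0$. The projected walk on the finite group $G/G_0$ is irreducible, so these times are finite and $\tau_j/j$ has a finite limit. By the strong Markov property, $w_{\tau_0}^{-1}w_{\tau_j}$ is a random walk on $G_0$. It is admissible, since a path from the identity to an element of $G_0$ can be cut at its visits to $G_0$. Hence $\liminf_j\tau_j^{-1}\log\norm{w_{\tau_j}}>0$ almost surely. There are finitely many cosets, so the theorem follows.
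\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The avalanche principle}

Fix $0<r<d$. For big classes $A,B,C$, put
\begin{align*}
\gap(B,C)&:=\frac{(B^{d-r+1}C^{r-1})(B^{d-r-1}C^{r+1})}{(B^{d-r}C^r)^2},\\
\alpha(A,B,C)&:=\frac{(A^{d-r}C^r)(B^d)}{(A^{d-r}B^r)(B^{d-r}C^r)}.
\end{align*}
Neither quantity changes when a class is rescaled. If $d=2$, then up to bounded error $-\frac12\log\gap(B,C)$ is the hyperbolic distance from $B$ to $C$, and $-\frac12\log\alpha(A,B,C)$ is the Gromov product of $A$ and $C$ at $B$. The following estimate, proved in the appendix, takes the place of thin triangles.

\begin{proposition}\label{prop:four}
There are constants $c_0,M>0$, depending only on $d$, with the following property. Let $A,B,C,D$ be big classes such that $\alpha(A,B,C)\ge\e$ and $\alpha(B,C,D)\ge\e$ for some $\e>0$. If $t:=\gap(B,C)/\e^2\le c_0$, then
\[ \left|\frac{(A^{d-r}D^r)(B^{d-r}C^r)}{(A^{d-r}C^r)(B^{d-r}D^r)}-1\right|\le M\,t^{1/(2\cdot d!)}. \]
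\end{proposition}

The fraction on the left equals $\alpha(A,C,D)/\alpha(B,C,D)$. For an isometry $u$, write
\[ \gap(u):=\gap(L,uL)=N_{r-1}(u)N_{r+1}(u)/N_r(u)^2. \]

\begin{corollary}\label{cor:avalanche}
There is $c_1>0$, depending only on $d$, with the following property. Suppose that isometries $u_1,\dots,u_m$ satisfy
\[ \gap(u_i)\le c_1\e^2\quad(i\le m),\qquad N_r(u_iu_{i+1})\ge\e\,N_r(u_i)N_r(u_{i+1})\quad(i<m). \]
Then $N_r(u_1\cdots u_m)\ge(\e/2)^{m-1}N_r(u_1)\cdots N_r(u_m)$.
\end{corollary}

\begin{proof}
Choose $c_1$ with $4c_1\le c_0$ and $M(4c_1)^{1/(2\cdot d!)}\le\frac12$. Let $A_0=L$ and $A_i=u_1\cdots u_iL$. It suffices to show that $\alpha(A_0,A_i,A_{i+1})\ge\e/2$ for $1\le i<m$. For $i=1$ this follows from the hypothesis. If it holds for $i-1$, apply Proposition \ref{prop:four} to $A_0,A_{i-1},A_i,A_{i+1}$, with $\e/2$ in place of $\e$. It gives
\[ \alpha(A_0,A_i,A_{i+1})\ge\tfrac12\alpha(A_{i-1},A_i,A_{i+1})\ge\e/2.\qedhere \]
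\end{proof}

\subsection{Dynamical degrees}\label{sec:dyn}

In this subsection and the next two, $\mu$ is a probability measure on a countable group acting by isometries, and $\sum\mu(g)\log\norm g<\infty$. We have $0\le\log N_k(g)\le k\log\norm g$. So Kingman's subadditive ergodic theorem applies to $\log(KN_k(w_n))$, and gives constants $\kappa_k$ with
\[ \tfrac1n\log N_k(w_n)\to\kappa_k\qquad\text{almost surely.} \]
For birational maps $\ell_k=\kappa_{d-k}$. The sequence $\kappa_k$ is concave, with $\kappa_0=\kappa_d=0$. Call $r$ a \emph{corner} if $\Delta:=2\kappa_r-\kappa_{r-1}-\kappa_{r+1}>0$.

\begin{proof}[Proof of Theorem \ref{thm:lln}(1)]
The upper bound for $\Lambda_k(w_n)$ follows from \eqref{eq:upper}. Since $\log\Lambda_k$ is concave in $k$ and vanishes for $k=0,d$, it is enough to prove the lower bound at a corner $r$.

As in \cite{MT}, we cut the walk in half. Write $w_n=u_1u_2$, where $u_1$ and $u_2$ consist of $n_1=\lfloor n/2\rfloor$ and $n_2=\lceil n/2\rceil$ steps. Both $u_1u_2$ and $u_2u_1$ have law $\mu^{*n}$. Fix $0<\eta<\Delta/20$. With probability tending to one, for each of the four elements $u_1$, $u_2$, $u_1u_2$, $u_2u_1$ and each $k$, the value of $\log N_k$ is within $\eta n$ of $\kappa_k$ times the number of steps. On this event
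\[ \gap(u_i)\le e^{-\Delta n_i+4\eta n},\qquad N_r(u_iu_j)\ge e^{-3\eta n}N_r(u_i)N_r(u_j)\quad(i\ne j). \]
So for large $n$, Corollary \ref{cor:avalanche} applies with $\e=e^{-3\eta n}$ to the sequence $u_1,u_2,u_1,u_2,\dots$. It gives
\[ \Lambda_r(w_n)\ge(\e/2)^2N_r(u_1)N_r(u_2)\ge\tfrac14e^{(\kappa_r-8\eta)n}. \]
Since $\eta$ can be arbitrarily small, the claim follows.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm:lln}(2)]
The index $r=d-k$ is a corner. Almost surely $\gap(L,w_nL)=e^{-\Delta n+o(n)}$. By the moment condition $\log N_r(g_{n+1})=o(n)$ almost surely, so $\alpha(L,w_nL,w_{n+1}L)=e^{o(n)}$. Fix such a sample path, and let $A$ be any big class. By \eqref{eq:siu}, the numbers $\alpha(A,L,w_nL)$ are bounded away from zero. Proposition \ref{prop:four}, applied to $A,L,w_nL,w_{n+1}L$, now shows that the quotients of consecutive terms of the sequence
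\[ \big(A^k(w_nL)^r\big)/N_r(w_n) \]
tend to $1$ exponentially fast. So this sequence converges. By the polarization identity
\[ k!\,A_1\cdots A_k=\sum_{I\subseteq\{1,\dots,k\}}(-1)^{k-|I|}\Big(L+\sum_{i\in I}A_i\Big)^k, \]
we may replace $A^k$ by any product of $k$ classes. For birational maps, this is the ratio in the statement.
\end{proof}

\subsection{Free subgroups}

\begin{proof}[Proof of Theorem \ref{thm:lln}(3)]
The sequence $\kappa_k$ is not identically zero, so it has a corner $r$, and $\kappa_r>0$. Cut both walks in half, writing $w_n=u_1u_2$ and $w_n'=u_3u_4$. As $\mu$ is symmetric, each $u_i^{\pm1}$, and each product $u_i^{\pm1}u_j^{\pm1}$ with $i\ne j$, has the law of the random walk after the corresponding number of steps. So with probability tending to one, the estimates of Section \ref{sec:dyn} hold for all these elements. We take $\eta<\min\{\Delta/20,\kappa_r/8\}$, so that $(\e/2)N_r(u_i^{\pm1})\ge2$ for large $n$.

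A reduced word of length $m$ in $w_n,w_n'$ expands to a word of length $2m$ in the $u_i^{\pm1}$, in which adjacent letters have different indices. By Corollary \ref{cor:avalanche}, the element $g$ which it represents has $N_r(g)\ge4^m$. Hence $w_n$ and $w_n'$ generate freely. If $g\ne1$, then $g^j$ has reduced length at least $j$, and so $\Lambda_r(g)\ge4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tits}]
Suppose $G$ is non-elementary. By Lemma \ref{lem:elementary}, so is some finitely generated subgroup. By Theorem \ref{thm:drift2}, simple random walk on this subgroup has positive drift, and Theorem \ref{thm:lln}(3) provides the free group.

Suppose $G$ is elementary. Lemma \ref{lem:elementary} gives the bound on the index. It also shows that no commutator $[f^{d!},g^{d!}]$ is loxodromic, since all the characters vanish on it. So the two cases exclude each other. This also proves the test stated in the introduction.
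\end{proof}

\section{Groups without loxodromic elements}\label{sec:poly}

We prove Theorem \ref{thm:poly} in three stages. Degrees grow subexponentially, they do so uniformly over all Lorentzian cones, and this uniformity implies a polynomial bound. For a set $S$, we write $S^m$ for the set of products of $m$ elements of $S$.

\subsection{Subexponential growth}

For matrices, the next lemma follows from the theorem of Berger and Wang \cite{BW}.

\begin{lemma}\label{lem:subexp}
Let a countable group $G$ act by isometries with no loxodromic element, and let $S\subset G$ be a bounded set containing the identity. Then $\sup_{g\in S^m}\norm g=e^{o(m)}$.
\end{lemma}

\begin{proof}
We use induction on $d$, with the conventions of Section \ref{sec:drift}. Suppose the action is irreducible, and choose a symmetric measure of full support with finite first moment. Positive drift would produce loxodromic elements by Section \ref{sec:dyn}. So $G$ is bounded, by Proposition \ref{prop:irreducible}.

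Otherwise a finite index subgroup $G_0$ preserves a proper flat $F=F(\theta)$ of $\cN^*$. Let $T$ be a set of right coset representatives containing the identity. The set $S_0=G_0\cap TST^{-1}$ is bounded and $S^m\subseteq S_0^mT$, so it suffices to treat $S_0$. By Proposition \ref{prop:split}(3), the elements of $G_0$ have zero spectrum on $F$ and on $Q$, so they act there as non-loxodromic isometries. By part (1) of the same proposition, $S_0$ is bounded in both actions.

Fix $\eta>0$. By induction there is $m$ such that $2K\le e^{\eta m}$, and such that $N_1^F$ and $N_1^Q$ are at most $e^{\eta m}$ on $S_0^m$. By Proposition \ref{prop:split}(2), there is a big class $A=L+t\theta$ with $N_1(g;A)\le2e^{\eta m}$ for all $g\in S_0^m$. Then \eqref{eq:submult} gives $N_1(g;A)\le e^{2\eta mj}$ on $S_0^{mj}$, for every $j$. Changing the base class from $A$ to $L$ costs a constant factor, and $\eta$ was arbitrary.
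\end{proof}

\subsection{Uniformity}

\begin{lemma}\label{lem:semicont}
Let $g_n$ be non-loxodromic isometries of Lorentzian cones of degree $d$, with $\sup\norm{g_n}<\infty$. Then the isometry $g=(g_n)$ of the ultraproduct is not loxodromic.
\end{lemma}

\begin{proof}
Otherwise there is $r$ with $\Lambda_r(g)^2>\Lambda_{r-1}(g)\Lambda_{r+1}(g)$, and $\Lambda_r(g)>1$. We have $N_k(g^j)=\Lambda_k(g)^je^{o(j)}$ for each $k$. So if $\eta>0$ is small and $j$ is large, then with $\e=e^{-\eta j}$,
\[ \gap(g^j)<c_1\e^2,\qquad N_r(g^{2j})>\e\,N_r(g^j)^2,\qquad (\e/2)N_r(g^j)>1. \]
These strict inequalities hold for $g_n$ in place of $g$, for $\cU$-almost every $n$. Corollary \ref{cor:avalanche}, with every $u_i$ equal to $g_n^j$, then gives $\Lambda_r(g_n^j)>1$, a contradiction.
\end{proof}

For matrices the next statement is a consequence of Bochi's inequality \cite{Bochi}. Compactness arguments of this kind for groups of isometries appear in work of Breuillard and Fujiwara \cite{BF}.

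\begin{lemma}\label{lem:uniform}
For every $R\ge1$ there is $m_0=m_0(d,R)$ with the following property. Consider any Lorentzian cone of degree $d$, with any base class. Let $S$ be a set of isometries of norm at most $R$, which contains the identity and generates a group with no loxodromic element. Then $\norm g\le2^m$ for all $m\ge m_0$ and $g\in S^m$.
\end{lemma}

\begin{proof}
If not, there are cones $\cN_n$, sets $S_n$ as in the statement, and words in $S_n$ of lengths $m_n\to\infty$ with norms greater than $2^{m_n}$. Fix $k$, and cut the $n$-th word into $q_n=\lfloor m_n/k\rfloor$ blocks of length $k$ and a remainder. If $b_n$ is the largest norm of a block, then \eqref{eq:submult} gives
\[ 2^{m_n}\le(Kb_n)^{q_n}(KR)^k. \]
So $b_n\ge2^{k-1}/K$ for large $n$. The letters of the blocks of largest norm therefore define $k$ isometries of the ultraproduct, each of norm at most $R$, whose product has norm at least $2^{k-1}/K$.

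Let $S$ consist of the identity and all these isometries, for all $k$. This set is countable and bounded. By Lemma \ref{lem:semicont}, the group it generates has no loxodromic element. This contradicts Lemma \ref{lem:subexp}.
\end{proof}

\subsection{Changing the base class}

Put $R_0=(16(d+1))^d$.

\begin{lemma}\label{lem:renorm}
For every $R\ge1$ there is $C=C(d,R)$ with the following property. Let $S$ be a finite set of isometries, which contains the identity and generates a group with no loxodromic element. Let $A$ be a big class with $N_1(g;A)\le R$ for $g\in S$. Then there is a big class $A'$ such that
\[ A\preceq A'\preceq CA\qquad\text{and}\qquad N_1(g;A')\le R_0\quad\text{for all }g\in S^2. \]
\end{lemma}

\begin{proof}
Rescale so that $(A^d)=1$. Choose an even $m\ge m_0(d,R)$ with $2^m\ge K$. By Lemma \ref{lem:uniform} and \eqref{eq:siu}, we have $gA\preceq4^mA$ for $g\in S^m$. Define
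\[ v_j:=\max\{(h_1A\cdots h_dA):\ h_1,\dots,h_d\in S^j\}. \]
Then $v_0=1$ and $v_m\le4^{md}$, so $v_{j+2}\le16^dv_j$ for some $j\le m-2$. Choose $h_1,\dots,h_d$ attaining the maximum $v_j$, and put
\[ A':=A+h_1A+\cdots+h_dA. \]
Then $A\preceq A'\preceq(1+d4^m)A$, and $(A'^d)\ge v_j$. For $g\in S^2$, the product $(gA'\cdot A'^{d-1})$ expands into $(d+1)^d$ terms, each of which is at most $v_{j+2}$. Hence $N_1(g;A')\le(d+1)^d16^d=R_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $S$ be a finite symmetric generating set containing the identity. Lemma \ref{lem:renorm}, applied to $S$ and $L$, gives a class $A_1$ with $L\preceq A_1\preceq C_SL$, such that $N_1(g;A_1)\le R_0$ on $S^2$. Now apply the lemma successively to $S^2,S^4,\dots$, always with $R=R_0$, and put $C_1=C(d,R_0)$. We obtain big classes $A_t$ with
\[ L\preceq A_t\preceq C_SC_1^{t-1}L,\qquad N_1(g;A_t)\le R_0\quad\text{for }g\in S^{2^t}. \]
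For $|g|\le2^t$, it follows from \eqref{eq:siu} that
\[ gL\preceq gA_t\preceq KR_0A_t\preceq KR_0C_SC_1^{t-1}L. \]
So $\norm g$ is at most a constant times $(1+|g|)^{\log_2C_1}$. For birational maps $\deg_1(g)\le\norm g^{d-1}$, and we may take $a=(d-1)\log_2C_1$.
\end{proof}

\appendix
\section{The four-point estimate}

Here we prove Proposition \ref{prop:four}. Implied constants depend only on $d$, and we write $s=d-r$. The plan is to replace the factors of $(B^sC^r)$ one at a time until we reach $(A^sD^r)$, and to control each replacement by Ptolemy's inequality.

Let $n_k=(B^{d-k}C^k)$ and $\delta=\gap(B,C)\le1$. Rescale $B$ and $C$ so that $n_r=1$ and $n_{r-1}=n_{r+1}=\sqrt\delta$. By log-concavity, $n_k\le\sqrt\delta$ for all $k\ne r$. Put $Z=B+C$, so that $1\le(Z^d)\le2^d$, and let
\[ a_i=(A^iZ^{d-i}),\qquad e_j=(D^jZ^{d-j}). \]
We may assume that $t\le1$.

\begin{lemma}\label{lem:small}
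There is $\eta=O(t^{1/(2\cdot d!)})$ such that for $0\le i\le s$ and $0\le j\le r$,
\[ (A^iB^{s-i+1}Z^{r-1})\le\eta\,a_i,\qquad(D^jC^{r-j+1}Z^{s-1})\le\eta\,e_j. \]
\end{lemma}

\begin{proof}
The hypotheses are unchanged if we reverse the order of $A,B,C,D$ and exchange $r$ with $s$. So it suffices to prove the first inequality. Put $\beta_i=(A^iB^{s-i+1}Z^{r-1})/a_i$.

We start with $i=s$. For $j<r$, use \eqref{eq:rKT} with $B$ in place of $A$, followed by the hypothesis $\alpha(A,B,C)\ge\e$. This gives
\[ (A^sB^{r-j}C^j)\le K\frac{(A^sB^r)}{(B^d)}\,n_j\le K\frac{(A^sC^r)}\e\sqrt\delta\le K\sqrt t\,a_s. \]
Expanding $Z^{r-1}$, we find that $\beta_s=O(\sqrt t)$.

Now let $i<s$ and $m=s-i$. Consider the form $\langle\bx\rangle=(A^iZ^{r-1}\bx)$, of degree $m+1$. We have
\[ \langle B^{m+1}\rangle=\beta_ia_i,\qquad\langle ZB^m\rangle\le\langle Z^{m+1}\rangle=a_i. \]
So \eqref{eq:siu} gives $Z\preceq(K/\beta_i)B$ with respect to this form. Therefore
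\[ a_{i+1}=\langle AZ^m\rangle\le(K/\beta_i)^m\langle AB^m\rangle=(K/\beta_i)^m\beta_{i+1}a_{i+1}. \]
Thus $\beta_i\le K\beta_{i+1}^{1/m}$, and the lemma follows by descending induction on $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:four}]
By taking $c_0$ small, we may make $\eta$ smaller than any given constant depending only on $d$. For $0\le i\le s$ and $0\le j\le r$, put
\[ p(i,j):=\frac{(A^iB^{s-i}C^{r-j}D^j)}{a_ie_j}. \]
The fraction in the proposition is $p(0,0)p(s,r)/\big(p(s,0)p(0,r)\big)$. Below we use $B,C\preceq Z$ freely, and always apply \eqref{eq:rKT} with $Z$ in place of $A$. In particular $p(i,j)\le K$.

We first bound $p(i,0)$ from below. Expand $a_i=(A^i(B+C)^{d-i})$ into $2^{d-i}$ terms. A term with more than $s-i$ factors $B$ is at most $\eta a_i$, by Lemma \ref{lem:small}. A term with more than $r$ factors $C$ is at most
\[ Ka_i\,(C^{r+1}Z^{s-1})/(Z^d)\le K\eta a_i, \]
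by \eqref{eq:rKT} and the case $j=0$ of that lemma. All other terms equal $(A^iB^{s-i}C^r)$. For small $\eta$ this product is therefore at least $2^{-d-1}a_i$, and so $p(i,0)\ge2^{-2d-1}$. By symmetry $p(0,j)\ge2^{-2d-1}$.

Next fix $i<s$ and $j<r$, and let $\bz=A^iB^{s-i-1}C^{r-j-1}D^j$. By \eqref{eq:rKT} and Lemma \ref{lem:small},
\[ (AB\bz)\le K(A^{i+1}B^{s-i}Z^{r-1})\,e_j\le K\eta\,a_{i+1}e_j, \]
and symmetrically $(CD\bz)\le K\eta\,a_ie_{j+1}$. Apply Lemma \ref{lem:ptolemy} to $A,B,C,D$, and divide by $\sqrt{a_ia_{i+1}e_je_{j+1}}$. The result is
\begin{equation}\label{eq:square}
\Big|\sqrt{p(i,j)\,p(i+1,j+1)}-\sqrt{p(i+1,j)\,p(i,j+1)}\Big|\le K\eta.
\end{equation}
If $p(i+1,j)$ and $p(i,j+1)$ are at least $c$, and $K\eta\le c/2$, then \eqref{eq:square} gives $p(i+1,j+1)\ge c^2/(4K)$. By induction on $i+j$, all the $p(i,j)$ are bounded below by a positive constant depending only on $d$, once $\eta$ is small enough. Hence \eqref{eq:square} yields
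\[ \frac{p(i,j)\,p(i+1,j+1)}{p(i+1,j)\,p(i,j+1)}=1+O(\eta). \]
The product of these ratios over all $i<s$ and $j<r$ is the fraction we wished to estimate. So that fraction is $1+O(\eta)$, as claimed.
\end{proof}

\end{document}
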